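\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\overline{\mathcal{M}}}

\begin{document}

\title{Holomorphic Discs and Real Rational Curves on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct rational curves over $\R$ on projective K3 surfaces by following holomorphic discs across walls in a K\"ahler cone. Every sphere or torus component of the real locus carries a non-constant morphism from $\PP^1_{\R}$, provided that some real period is not an integer multiple of its area. This condition always holds in geometric Picard number one. We also prove that such curves are dense in the real locus of a generic real K3 surface of any degree, for every topological type except the connected surface of genus ten.
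\end{abstract}

\section{Introduction}

Every complex projective K3 surface contains a rational curve, by a theorem of Bogomolov and Mumford \cite{MM}. Chen, Gounelas and Liedtke \cite{CGL} showed that there are always infinitely many, and Chen and Lewis \cite{CL} showed that on a very general surface they are dense in the Euclidean topology. When the surface $X$ is defined over $\R$, these theorems do not produce curves over $\R$, since the curves might all occur in conjugate pairs. By a \emph{real rational curve} we will mean a non-constant morphism $f:\PP^1_{\R}\to X$. We say that a subset of $X(\R)$ \emph{carries} $f$ if it contains the circle $f(\PP^1(\R))$. There are then two basic problems. Does a real K3 surface with a real point contain a real rational curve? Are such curves dense in $X(\R)$?

The closest earlier result is the real Yau--Zaslow formula of Kharlamov and R\u{a}sdeaconu \cite{KR1}\cite{KR2} (see also \cite{Cr}). They count with signs the conjugation invariant rational curves in the primitive class of a generic real K3 surface of genus $g$. With $\chi=\chi(X(\R))$, the counts $w_g$ satisfy
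\begin{align}\label{KR}
\sum_{g\geq 0}w_gq^g=\prod_{n\geq 1}(1+q^n)^{-\chi}(1-q^{2n})^{-(24-\chi)/2}.
\end{align}
This gives real rational curves in many cases, for instance when $w_g\neq 0$ and the members of the linear system have homologically non-trivial real loci. However, $w_g$ vanishes when $\chi=0$ and $g$ is odd. The count also includes curves whose normalization is the conic without real points, it does not distinguish the components of $X(\R)$, and it involves only finitely many curves. Other methods do not fill this gap. The real Noether--Lefschetz theory of Benoist and Wittenberg \cite{Ben}\cite{BW} gives new curves only on special members of a family. The recent results for rationally connected varieties \cite{Wu} do not apply, since rational curves on a K3 surface do not move. To our knowledge, both problems have remained open even for generic surfaces.

Our approach comes from the work of Y.-S. Lin \cite{Lin} on reduced open Gromov--Witten invariants. Lin considers a smooth rational curve $L$ in a K3 surface, and discs with boundary on $L$ which become holomorphic after a hyperK\"ahler rotation. When the K\"ahler class crosses a hyperplane $\beta^{\perp}$, closed rational curves of class $\beta$ appear, and discs are born at their intersections with $L$. Starting from a chamber without discs, Lin expresses the open invariants by the closed ones and deduces a multiple cover formula. We apply this idea to a component $L$ of $X(\R)$, which is a complex curve after rotation. A disc with boundary on $L$ is then one half of a real rational curve.

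We obtain the following results. Let $\Omega$ be the holomorphic $2$-form.
\begin{enumerate}
\item If $L$ is a sphere or a torus, and $\int_x\Omega\big/\int_L\Omega\in\R\setminus\Z$ for some integral $2$-cycle $x$, then $L$ carries a real rational curve (Theorem \ref{exist}). This covers \emph{every} surface of geometric Picard number one with such a component. When $\chi=0$, it covers every surface with a real point and geometric Picard number at most nine.
\item If $\chi\neq-18$, then on Lebesgue almost every real polarized K3 surface, each component of the real locus carries a real rational curve (Theorem \ref{ae}).
\item If $\chi\neq -18$, then on a Baire generic real polarized K3 surface, every non-empty open subset of the real locus carries a real rational curve (Theorem \ref{dense}). This is the real counterpart of the theorem of Chen and Lewis.
\end{enumerate}
A non-empty real locus has a sphere or a torus component unless it is connected of genus at least two. The condition $\chi\neq-18$ excludes only the connected surface of genus ten, which is one of the $74$ deformation types with real points \cite{DIK}. The cases we do not settle are listed in Remark \ref{limits}.

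Two observations allow us to work without virtual fundamental cycles. Along the path $[\omega]+t[L]$ all walls contribute with the same sign. At the end of this path there are no discs, because a real curve of bounded degree can enclose only a bounded multiple of the area of $L$.

Section two collects what we need about real K3 surfaces and families of discs. Section three proves the wall-crossing and vanishing statements and deduces the existence theorems. Section four localizes the wall-crossing at one point and proves the density theorem.

\section{Real K3 Surfaces and Holomorphic Discs}

\subsection{HyperK\"ahler Rotation of a Real K3 Surface}\label{rot}

Let $X$ be a projective K3 surface over $\R$ with $X(\R)\neq\emptyset$. We also write $X$ for the underlying four-manifold, and $\sigma$ for the complex conjugation. We identify $\Lambda=H_2(X,\Z)$ with $H^2(X,\Z)$, and write $\omega\cdot x$ for $\int_x\omega$. Let $\Lambda_{\pm}$ be the $(\pm1)$-eigenlattices of $\sigma$ and let $r$ be the rank of $\Lambda_+$. The Lefschetz formula gives
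\begin{align}\label{lef}
\chi=2r-20.
\end{align}
The class of a $\sigma$-invariant complex curve lies in $\Lambda_-$. We fix an ample class $H\in\Lambda_-$. Standard facts on K3 surfaces can be found in \cite{Hu}.

\begin{definition}
A triple $(\omega,\eta,\kappa)$ consists of the three K\"ahler forms of a hyperK\"ahler metric, ordered so that $\omega+i\eta$ is holomorphic for the complex structure with K\"ahler form $\kappa$. Then $\Theta=\kappa-i\eta$ is holomorphic for the complex structure $I$ with K\"ahler form $\omega$. The triple is adapted to a closed connected surface $L\subset X$ if $\Theta|_L=0$, that is, if $L$ is an $I$-holomorphic curve. We orient $L$ by $\omega$.
\end{definition}

Let $\kappa$ be the Ricci-flat form in the class $H$ \cite{Y}. By uniqueness, $\sigma^*\kappa=-\kappa$. Scale $\Omega=\omega+i\eta$ so that $\sigma^*\Omega=\bar\Omega$ and $\omega^2=\kappa^2$. The triple $(\omega,\eta,\kappa)$ is adapted to each component $L$ of $X(\R)$, and $\sigma$ is $I$-holomorphic. This is known as Donaldson's trick \cite{DIK}. The lattice $\Lambda_+$ has signature $(1,r-1)$ and contains $[L]$, and $L^2=2g(L)-2$.

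\begin{rmk}\label{reflect}
A non-constant holomorphic disc with boundary in $U\subset X(\R)$ extends by Schwarz reflection to a map $f:\PP^1\to X$ with $f(\bar z)=\sigma f(z)$. Thus $U$ carries a real rational curve, whose $H$-degree is twice the area of the disc.
\end{rmk}

Let $B$ be the real locus of a small Kuranishi space of $(X,H)$. We trivialize the family $\{X_s\}_{s\in B}$ smoothly and $\sigma$-equivariantly. By the local Torelli theorem, $s\mapsto([\omega_s],[\eta_s])$ identifies $B$ with an open subset of
\begin{align}\label{period}
\{x\in\Lambda_+\otimes\R\mid x^2=H^2\}\times\{y\in\Lambda_-\otimes\R\mid y\cdot H=0,\ y^2=H^2\}.
\end{align}
For an open set $U\subset X(\R)$, let $A_U\subset B$ be the set of $s$ such that $U$ carries a real rational curve of $X_s$. This is a countable union of compact sets. Indeed, the pairs $(s,f)$ with $\|df\|_{\infty}\leq n$, and with $s$ and $f(\PP^1(\R))$ in given compact subsets of $B$ and $U$, form a compact space by the Arzel\`a--Ascoli theorem.

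We will use three facts about rational curves on a complex K3 surface.
\begin{itemize}
\item[(R1)] There are only finitely many of bounded area, since the surface is not uniruled.
\item[(R2)] On a projective K3 surface, every non-zero effective divisor is linearly equivalent to a sum of rational curves \cite{MM}\cite{BHT}.
\item[(R3)] A projective K3 surface contains infinitely many rational curves \cite{CGL}.
\end{itemize}

\subsection{Discs in Two-Parameter Families}

Let $(\omega_t,\eta_t,\kappa_t)$, $t\in[t_0,t_1]$, be a smooth path of triples adapted to $L$. For $q=(t,\vartheta)$ in the rectangle $Q=[t_0,t_1]\times[-1,1]$, put
\begin{align*}
\kappa_q-i\eta_q=e^{-i\vartheta}\Theta_t .
\end{align*}
Let $J_q$ be the complex structure with K\"ahler form $\kappa_q$ and holomorphic form $\omega_t+i\eta_q$. Then $L$ is special Lagrangian for every $q$, so its Maslov class vanishes. Following \cite{Lin}, we call $Z_{\gamma}=\int_{\gamma}\Theta_t$ the central charge of $\gamma\in H_2(X,L)$. A non-constant $J_q$-holomorphic disc or sphere with relative class $\gamma$ satisfies
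\begin{align}\label{phase}
e^{-i\vartheta}Z_{\gamma}=\int_{\gamma}\kappa_q>0 .
\end{align}
A sphere of class $\beta\in\Lambda$ satisfies in addition $\omega_t\cdot\beta=0$. There is an exact sequence
\begin{align}\label{seq}
0\to\Z[L]\to\Lambda\to H_2(X,L)\to H_1(L)\to 0,
\end{align}
and we will count discs whose class $\gamma$ is the image of some $\beta\in\Lambda$. The lifts of $\gamma$ are the classes $\beta_j=\beta+j[L]$, $j\in\Z$.

Let $\M_{\gamma}$ be the space of pairs $(q,u)$, where $u$ is a stable $J_q$-holomorphic disc of class $\gamma$ without marked points. A stable disc is a tree of discs and spheres. We include the configurations in which the boundary circle has collapsed. Such a configuration is a closed stable curve of genus zero, in some class $\beta_j$, with one marked point mapped to $L$. As in \cite{Lin}, it is said to be of \emph{type II}. The space $\M_{\gamma}$ is compact and Hausdorff, and Gromov compactness also holds for convergent sequences of almost complex structures \cite{Fr}\cite[\S 7.4.1]{FOOO}.

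We call a disc or a sphere \emph{simple} if its domain is smooth and has an interior point $z$ with $du(z)\neq0$ and $u^{-1}(u(z))=\{z\}$. If a non-constant disc or sphere with smooth domain is not simple, then its class is a sum of at least two classes of non-constant discs or spheres. For discs this follows from Lazzarini's decomposition theorem \cite{La}. Let $\M^{\,*}_{\gamma}\subset\M_{\gamma}$ consist of the simple discs and the type II points whose curve is a simple sphere. A stable disc that is close to an element of $\M^{\,*}_{\gamma}$ is again of one of these two kinds, also after a small change of $J_q$.

\subsection{Signs at the Boundary of Type II}

Fix a spin structure on $L$ and orient $Q$ by $dt\wedge d\vartheta$. Over $Q$, spheres have expected dimension zero and discs have expected dimension one. We use the following standard statement. See \cite[Chapter 3]{MS} for transversality, and \cite[\S 7.4.1, Chapter 8]{FOOO} for gluing and orientation at a collapsed boundary. It is the transverse case of the boundary description behind the wall-crossing formulas of Fukaya \cite{F} and Lin \cite{Lin}.

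\begin{thm}\label{standard}
Replace $\{J_q\}$ by a generic family of $\kappa_q$-tame almost complex structures. Over the interior of $Q$ the following holds. The simple spheres are isolated, carry signs, and are transverse to $L$. The space $\M^{\,*}_{\gamma}$ is an oriented one-manifold, whose boundary is its set of type II points. Up to one universal sign, the sign of a boundary point is the sign of its sphere times the local intersection number with $L$ at the marked point.
\end{thm}

We return to the integrable family $\{J_q\}$.

\begin{cor}\label{zero}
Let $K$ be an open and closed subset of $\M_{\gamma}$ which is contained in $\M^{\,*}_{\gamma}$ and lies over the interior of $Q$. After a small generic perturbation of $\{J_q\}$, the signed number of type II points near $K$ is zero.
\end{cor}
\begin{proof}
By Gromov compactness, the perturbed moduli space is the disjoint union of a compact part near $K$ and a compact part near $\M_{\gamma}\setminus K$. The first part is a compact oriented one-manifold by Theorem \ref{standard}, so its boundary has signed cardinality zero.
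\end{proof}

Our spheres need not be immersed. The next lemma shows that this does not affect their sign.

\begin{lem}\label{mult}
Let $u$ be a simple $J_{q}$-holomorphic sphere of class $\beta$ at an interior point $q\in Q$. Assume that $\frac{d}{dt}(\omega_t\cdot\beta)\neq0$ at $q$, and let $\epsilon$ be its sign. After a small generic perturbation, the signed number of spheres near $(q,u)$ is $\epsilon\, m(u)$, where $m(u)$ is a positive integer.
\end{lem}
\begin{proof}
Consider the period $P=\omega_t\cdot\beta+i\,\eta_{(t,\vartheta)}\cdot\beta$ as a map $Q\to\C$. We have $\partial_{\vartheta}P=i\,\kappa_q\cdot\beta$ at $q$, and $\kappa_q\cdot\beta>0$. So $P$ has a non-degenerate zero of sign $\epsilon$ at $q$. Together with (R1), this shows that $(q,u)$ is an isolated solution. The number in question is its local degree.

Near $q$, the family is induced by a smooth map from $Q$ to the Kuranishi space of $(X,J_q)$. Choose holomorphic coordinates $(z_1,\dots,z_{20})$ on that space, with $z_1$ the period of $\beta$. The pull-back of $z_1$ is $P$ times a nowhere vanishing function. Scale the other $19$ components of the map to zero. During this homotopy, spheres of class $\beta$ occur only over $q$, so the local degree is unchanged. At the end we have the holomorphic family over the $z_1$-axis, reparametrized by a local diffeomorphism of sign $\epsilon$. For a holomorphic family, the finite dimensional reduction of the Cauchy--Riemann equation is a holomorphic germ $(\C^n,0)\to(\C^n,0)$. Its zero is isolated, so its local degree $m(u)$ is positive.
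\end{proof}

\section{The Existence of Real Rational Curves}

Fix a component $L$ of $X(\R)$, and let $(\omega,\eta,\kappa)$ and $I$ be as in Section \ref{rot}. Assume that $[\omega]$ is not proportional to $[L]$. This is automatic if $g(L)\leq1$, and it implies $r\geq2$. Put
\begin{align*}
a_t=[\omega]+t[L],\qquad 0\leq t<T=\begin{cases}\frac12\,\omega\cdot L&\text{if }g(L)=0,\\ \infty&\text{if }g(L)\geq1.\end{cases}
\end{align*}
We have $a_t^2>0$ and $a_t\cdot L>0$. Moreover $a_t\cdot R\geq\omega\cdot R>0$ for every other irreducible $I$-holomorphic curve $R$. Hence $a_t$ is a K\"ahler class for $I$.

Let $\omega_t$ be the Ricci-flat form whose class is a positive multiple of $a_t$, with $\omega_t^2=\kappa^2$. It is $\sigma$-invariant by uniqueness, and $(\omega_t,\eta,\kappa)$ is a path of triples adapted to $L$. Let $X_t$ be the K3 surface with holomorphic form $\omega_t+i\eta$. It has the real structure $\sigma$ and the ample class $H=[\kappa]$, and $X_0=X$. We will use the lattices
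\begin{align*}
N=\{x\in\Lambda\mid \eta\cdot x=0\},\qquad N_t=\{x\in N\mid a_t\cdot x\in\Z\,(a_t\cdot L)\}.
\end{align*}
Notice that $N$ contains $\Lambda_+$ and $H$.

\begin{lem}\label{noghost}
Let $\gamma$ be the image of a class $\beta\in N\setminus N_t$. If $X_t$ contains a stable disc of class $\gamma$, then $L$ carries a real rational curve of $X_t$.
\end{lem}
\begin{proof}
Suppose that no component is a non-constant disc. Then the spheres add up to a lift $\beta_j$ with $a_t\cdot\beta_j=0$, which gives $\beta\in N_t$. So there is a non-constant disc, and Remark \ref{reflect} applies.
\end{proof}

\begin{definition}
Let $0<\tau<T$. A class $\beta\in N$ is $\tau$-admissible if its image in $H_2(X,L)/\mathrm{torsion}$ is primitive and
\begin{align}\label{adm}
\beta^2>0,\qquad H\cdot\beta>0,\qquad a_0\cdot\beta<0<a_{\tau}\cdot\beta .
\end{align}
\end{definition}
Such a class has $L\cdot\beta>0$. Hence it is also $\tau'$-admissible for $\tau<\tau'<T$.

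\begin{lem}\label{lattice}
The $\tau$-admissible classes generate $N$. They are not contained in a finite union of subgroups of infinite index.
\end{lem}
\begin{proof}
The classes $a_0$ and $a_{\tau}$ are independent, so some $y\in\Lambda_+$ satisfies $a_0\cdot y<0<a_{\tau}\cdot y$. Then $y+nH$ satisfies (\ref{adm}) for large $n$. Thus (\ref{adm}) defines a non-empty open cone in $N\otimes\R$. Let $v\in N$ lie in this cone. The rank $m$ of $N$ is at least three. Choose a basis $e_1,\dots,e_m$ with $[L]\in\Z e_1$ and $v\in\Z e_1+\Z e_2$. For large $n$, the classes
\begin{align*}
nv+e_3,\qquad nv+e_3+e_i\quad(i\neq3)
\end{align*}
lie in the cone, and they generate $N$. Their images in $N/\Z e_1$ are primitive. They stay primitive in $H_2(X,L)/\mathrm{torsion}$ by (\ref{seq}), since $\Lambda/N$ and $H_1(L)$ are torsion free. For the second statement, take $v$ outside the real spans of the given subgroups. Then $nv+e_3$ avoids them for large $n$.
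\end{proof}

\subsection{Wall-Crossing with a Definite Sign}

\begin{thm}\label{wall}
Let $\beta\notin N_0$ be $\tau$-admissible, with image $\gamma\in H_2(X,L)$. Then at least one of $X_0$ and $X_{\tau}$ contains a stable disc of class $\gamma$.
\end{thm}
\begin{proof}
Assume that neither does. The class $\gamma$ may split in many ways on $X_t$, so we first make a perturbation which destroys the real structure.

\emph{Step 1.} We claim that there is an arbitrarily small deformation $(I',\Theta',L')$ of $(I,\Theta,L)$, with $L'$ holomorphic, whose central charge $Z'$ satisfies
\begin{align}\label{generic}
Z'_{\gamma'}\in\R Z'_{\gamma}\quad\Longrightarrow\quad\gamma'\in\Z\gamma+\mathrm{torsion}.
\end{align}
Since $L$ is smooth and connected, $H^1(\mathcal{O}(L))=0$. So $L$ deforms over the whole hypersurface of the Kuranishi space of $I$ on which $[L]$ has type $(1,1)$. The periods of this hypersurface fill an open subset of an irreducible quadric spanning $\PP([L]^{\perp}\otimes\C)$. Also $Z_{\gamma}=H\cdot\beta\neq0$.

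If $\partial\gamma'=0$ and $\gamma'$ is rationally independent of $\gamma$, it follows that $Z'_{\gamma'}/Z'_{\gamma}$ is a non-constant holomorphic function of the deformation. If $\partial\gamma'\neq0$, move $L'$ in its linear system. This fixes $Z'_{\gamma}$. The derivative of $Z'_{\gamma'}$ along a holomorphic normal field $\nu$ is $\pm\int_{\partial\gamma'}\iota_{\nu}\Theta'$. Every holomorphic $1$-form on $L'$ has the form $\iota_{\nu}\Theta'$, so the ratio is again non-constant. A non-constant holomorphic function is real only on a closed nowhere dense set. The claim follows from Baire's theorem and the primitivity of $\gamma$.

We pull back by a diffeomorphism close to the identity, so that $L'=L$. Let $a'$ be the $(1,1)$-part of $[\omega]$ for $I'$, and put $a'_t=a'+t[L]$. For a small deformation these classes are K\"ahler for $0\leq t\leq\tau$. The normalized Ricci-flat forms give a path $(\omega'_t,\eta',\kappa')$ adapted to $L$. By the implicit function theorem it is $C^{\infty}$-close to $(\omega_t,\eta,\kappa)$. From now on, $\M_{\gamma}$ refers to this path, with $Q=[0,\tau]\times[-1,1]$.

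\emph{Step 2.} By (\ref{phase}), $\M_{\gamma}$ lies over the segment $\vartheta=\vartheta':=\mathrm{Arg}\,Z'_{\gamma}$, and $\vartheta'$ is close to zero. By our assumption and Gromov compactness, it has no element over $t=0$ or $t=\tau$ once the deformation is small enough.

By (\ref{phase}) and (\ref{generic}), every non-constant disc or sphere over this segment has class a positive integer multiple of $\gamma$, modulo torsion. So an element of $\M_{\gamma}$ has exactly one non-constant component, and this component is simple. Hence $\M_{\gamma}=\M^{\,*}_{\gamma}$. Corollary \ref{zero} shows that the signed number of type II points is zero.

\emph{Step 3.} We now compute this number. A sphere of class $\beta_j$ can occur only where $a'_t\cdot\beta_j=0$. Since $a'_t\cdot L$ has a positive lower bound on $[0,\tau]$, this happens for $j$ in a finite set $S$. We have $0\in S$ by (\ref{adm}).

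As $L\cdot\beta\neq0$, at most one lift has $L\cdot\beta_j=0$. For this lift, $a'_t\cdot\beta_j$ is a constant close to $a_0\cdot\beta_j$, which is non-zero because $\beta\notin N_0$. Therefore $L\cdot\beta_j\neq0$ for all $j\in S$. In particular, all spheres in these classes meet $L$. By Step 2 they are simple and lie over the interior of $Q$.

For $j\in S$, the function $\omega'_t\cdot\beta_j$ has a single zero, and its derivative there has the sign of $L\cdot\beta_j$. A perturbed sphere in the class $\beta_j$ meets $L$ with total intersection number $L\cdot\beta_j$. By Theorem \ref{standard} and Lemma \ref{mult}, the signed number of type II points is, up to the universal sign,
\begin{align}\label{sum}
\sum_{j\in S}\ \sum_{[u]=\beta_j}m(u)\,|L\cdot\beta_j| .
\end{align}
At the point of the segment where $a'_t\cdot\beta=0$, the class $\beta$ has type $(1,1)$, positive square and positive area. So that K3 surface is projective and $\beta$ is effective. By (R2), $\beta$ is a sum of classes of rational curves, and by Step 2 this sum has one term. Hence (\ref{sum}) is positive, which is a contradiction.
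\end{proof}

When $L$ is a sphere, the terms of (\ref{sum}) are the jumps in the wall-crossing formula of \cite{Lin}.

\subsection{A Chamber without Discs}

Lin obtains vanishing by letting the central charge tend to zero. We keep it fixed and shrink $L$ instead. The argument uses the signed area enclosed by a real curve, a quantity which also underlies Mikhalkin's quantum index \cite{Mi}.

\begin{thm}\label{vanish}
Let $\beta\in N$ satisfy $L\cdot\beta\neq0$, and let $\gamma$ be its image. There is a constant $M$, independent of $t\in[0,T)$, such that $X_t$ contains no stable disc of class $\gamma$ when
\begin{align*}
|a_t\cdot\beta|>M\,(a_t\cdot L).
\end{align*}
\end{thm}
\begin{proof}
Let $u$ be such a disc on $X_t$, and put $d=2H\cdot\beta$. Reflect the disc components of $u$ and add the conjugates of its spheres. The image is a $\sigma$-invariant algebraic curve $D$ of $H$-degree at most $d$. A general point of $D$ has at most $d$ preimages under $u$.

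The class $4H$ embeds $X_t$ over $\R$ in a fixed projective space, with fixed degree. Thus the pairs $(X_t,D)$ belong to a bounded family of real varieties. By Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}, the triples $(X_t,L,D)$ fall into finitely many semialgebraic homeomorphism types. For each type, fix a semialgebraic triangulation in which $L$ and $D$ are subcomplexes.

The class of $u$ in $H_2(D\cup L,L)$ is a simplicial $2$-chain $c$ in $D$. Its coefficients are the local degrees of $u$, so they are bounded by $d$. Hence only finitely many $c$ occur. Since $\partial\gamma=0$, we can fix for each of them a simplicial $2$-chain $w$ in $L$ such that $c+w$ is a cycle. Its class is a lift $\beta_j$ of $\gamma$. The coefficients of $w$ and the number $|\beta_j^2|$ are then bounded independently of $t$ and $u$. As
\begin{align*}
\beta_j^2=\beta^2+2j\,L\cdot\beta+j^2L^2
\end{align*}
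is a non-constant polynomial in $j$, the integer $j$ is bounded as well.

The form $\omega_t$ is the real part of the holomorphic form of $X_t$, so it vanishes on $D$. On $L$ it is an area form. Therefore
\begin{align*}
|\omega_t\cdot\beta|=\Big|\int_w\omega_t-j\int_L\omega_t\Big|\leq\big(\max|w|+|j|\big)\,\omega_t\cdot L ,
\end{align*}
where $\max|w|$ is the largest absolute value of a coefficient of $w$. The theorem follows, since $[\omega_t]$ is a positive multiple of $a_t$.
\end{proof}

\subsection{The Existence Theorems}

\begin{thm}\label{exist}
Let $X$ be a projective K3 surface over $\R$, and let $L$ be a component of $X(\R)$ which is a sphere or a torus. Assume that
\begin{align}\label{hyp}
\int_x\Omega\Big/\int_L\Omega\ \in\ \R\setminus\Z\qquad\text{for some }x\in H_2(X,\Z).
\end{align}
Then there is a non-constant morphism $f:\PP^1_{\R}\to X$ with $f(\PP^1(\R))\subset L$.
\end{thm}
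\begin{proof}
Condition (\ref{hyp}) says that $N_0\neq N$. Fix $\tau_0\in(0,T)$. By Lemma \ref{lattice}, there is a $\tau_0$-admissible class $\beta\notin N_0$. For $t\geq\tau_0$, the function $a_t\cdot\beta$ is positive and increases linearly. As $t\to T$, the function $a_t\cdot L$ tends to zero if $L$ is a sphere, and it is constant if $L$ is a torus. In both cases
\begin{align*}
\lim_{t\to T}\frac{a_t\cdot\beta}{a_t\cdot L}=\infty .
\end{align*}
By Theorem \ref{vanish}, some $X_{\tau}$ with $\tau>\tau_0$ has no stable disc in the class of $\beta$. By Theorem \ref{wall}, the surface $X=X_0$ has one. We conclude by Lemma \ref{noghost}.
\end{proof}

\begin{cor}
Let $L\subset X(\R)$ be a sphere or torus component. If the geometric Picard number of $X$ is less than $10+\chi/2$, then $L$ carries a real rational curve. This always applies when the geometric Picard number is one.
\end{cor}
\begin{proof}
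If (\ref{hyp}) fails, then $[\omega]/(\omega\cdot L)$ belongs to the dual lattice of $\Lambda_+$. Then $[\omega]^{\perp}\cap\Lambda_+$ has rank $r-1$ and consists of algebraic classes. Adding $H$, we see that the geometric Picard number is at least $r=10+\chi/2$. Finally, $r\geq2$.
\end{proof}

The proof also shows that (\ref{hyp}) can fail only for a discrete set of classes $[\omega]$ in the first factor of (\ref{period}). For components of higher genus, Theorem \ref{wall} alone gives the following.

\begin{thm}\label{ae}
Assume that $\chi\neq-18$. For Lebesgue almost every $s\in B$, each component of $X_s(\R)$ carries a real rational curve.
\end{thm}
\begin{proof}
By (\ref{lef}) we have $r\geq2$. So the points $s$ at which $[\omega_s]$ is proportional to a rational class form a null set. Fix a component $L$, and let $E$ be the Borel set obtained by removing these points from $B\setminus A_L$.

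Away from the locus $[\omega_s]\in\R[L]$, the space $B$ is foliated by the curves along which $[\eta_s]$ is fixed and the ray of $[\omega_s]$ moves towards $[L]$. Take $s\in E$, and apply the constructions of this section to $X_s$. For small $t$, the surfaces $X_t$ run along the leaf through $s$. Suppose that $X_{\tau}$ also belongs to $E$ for some $\tau>0$. Then $N_0$ and $N_{\tau}$ have infinite index in $N$. Lemma \ref{lattice} gives a $\tau$-admissible class outside both, and Theorem \ref{wall} and Lemma \ref{noghost} give a contradiction.

So every point of $E$ is isolated from one side in its leaf. Hence $E$ meets each leaf in a countable set, and $E$ is a null set by Fubini's theorem.
\end{proof}

\section{The Density of Real Rational Curves}

\subsection{Wall-Crossing at One Point}

A disc which has just been born has a small boundary. This allows us to prescribe the position of a real rational curve.

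\begin{prop}\label{birth}
Let $s(t)$, $|t|\leq\varepsilon$, be a smooth path in $B$. Let $u:\PP^1\to C$ be the normalization of a complex rational curve of class $\beta$ on $X_{s(0)}$. Assume that
\begin{align*}
\eta_{s(t)}\cdot\beta=0\ \text{ for all }t,\qquad \frac{d}{dt}\Big|_{t=0}\omega_{s(t)}\cdot\beta\neq0 .
\end{align*}
Assume also that at some $z\in\PP^1$, the map $u$ meets an open subset $U$ of a component $L\subset X(\R)$ transversally. Then $\{t\mid s(t)\in A_U\}$ contains an interval of positive length.
\end{prop}
\begin{proof}
The triples of the surfaces $X_{s(t)}$ form a path adapted to $L$. Let $\gamma$ be the image of $\beta$. Its central charge is the positive number $H\cdot\beta$, so $\M_{\gamma}$ lies over $\vartheta=0$. Consider the type II point $x=((0,0),u,z)$. It is isolated among type II points, by the assumption on the derivative, by (R1), and by transversality. So $x$ has a compact neighborhood $\mathcal{N}\subset\M_{\gamma}$, lying over the interior of $Q$, whose other points are simple discs with boundary in $U$.

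After shrinking $\mathcal{N}$, none of these discs lies over $t=0$. Otherwise a sequence of discs on $X_{s(0)}$ would converge to $x$. By Remark \ref{reflect} and (R1), infinitely many of them would lie in one $\sigma$-invariant irreducible curve, and this curve would be $C$. Then $\beta\in\Lambda_-$, so $\omega_{s(t)}\cdot\beta$ would vanish identically.

Suppose that the connected component of $x$ in $\mathcal{N}$ is a point. Since $\mathcal{N}$ is compact and Hausdorff, $x$ then has a neighborhood $K\subset\mathcal{N}$ which is open and closed in $\M_{\gamma}$. Each perturbed sphere near $u$ meets $L$ exactly once near $z$, always with the same sign. By Lemma \ref{mult}, the signed number of type II points near $K$ is $\pm m(u)\neq0$. This contradicts Corollary \ref{zero}.

Therefore the component of $x$ projects onto a non-trivial interval of values of $t$. For each $t\neq0$ in this interval, Remark \ref{reflect} gives $s(t)\in A_U$.
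\end{proof}

\subsection{Walls with an Elliptic Fibration}

It remains to find walls on which a complex rational curve crosses a given open set. For $k\in\Lambda_+\otimes\Q$ with $k^2=-H^2$, define
\begin{align*}
W_k=\{s\in B\mid\omega_s\cdot k=0\}.
\end{align*}
By (\ref{period}), this is a smooth hypersurface and $\omega_s\cdot k$ is a transverse coordinate.

\begin{lem}\label{walls}
If $r\geq2$, then the union of the $W_k$ is dense in $B$. For $s$ in a residual subset of $W_k$, the geometric N\'eron--Severi group of $X_s$ is spanned over $\Q$ by $H$ and $k$.
\end{lem}
\begin{proof}
The quotient $X/\sigma$ is a closed oriented four-manifold. Up to a factor of two, its rational intersection form is $\Lambda_+\otimes\Q$. Indefinite unimodular forms are isotropic, so $\Lambda_+\otimes\Q$ represents every rational number. Hence the quadric $k^2=-H^2$ has a rational point, and its rational points are dense in its real points. Given $s$, choose a real point of this quadric orthogonal to $[\omega_s]$ and approximate it by a rational point $k$. Then $W_k$ passes close to $s$.

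A rational class $x_++x_-$, with $x_{\pm}\in\Lambda_{\pm}\otimes\Q$, has type $(1,1)$ exactly when $\omega_s\cdot x_+=\eta_s\cdot x_-=0$. By (\ref{period}), these equations define a nowhere dense subset of $W_k$ unless $x_+\in\Q k$ and $x_-\in\Q H$.
\end{proof}

The next proof uses the fibrewise multiplication maps of Bogomolov and Tschinkel \cite{BT}. Elliptic fibrations also supply the dense curves in \cite{CL}.

\begin{prop}\label{supply}
Let $s\in W_k$, and assume that the geometric N\'eron--Severi group of $X_s$ is spanned over $\Q$ by $H$ and $k$. Let $U\subset X(\R)$ be open and non-empty. Then $X_s$ contains a complex rational curve $C$, with $[C]\notin\Q H$, which has a smooth branch meeting $U$ transversally.
\end{prop}
\begin{proof}
The class $H+k$ is isotropic, so over $\C$ there is a genus one fibration $\pi:X_s\to\PP^1$. Let $F$ be the fibre class. All fibres are irreducible, since the Picard number is two. No fibre contains an arc of $X(\R)$. Indeed, such a fibre would be $\sigma$-invariant, so $F$ would be a multiple of $H$. By the constant rank theorem, $\pi|_U$ has rank two on a dense open subset. After shrinking $U$, we may assume that it maps diffeomorphically onto a disc $\Delta$ of regular values.

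Put $d=H\cdot F$, and regard $H$ as a line bundle. Over any disc of regular values, choose as origin a holomorphic section $o$ with $d\,o\sim H|_E$ on each fibre $E$. A basis of periods then gives a real analytic coordinate $y\in\R^2/\Z^2$ along the fibres. The level sets of $y$ are holomorphic curves, and the foliation they define does not depend on the choices. So the restriction of $dy$ to a complex curve has rank zero or two at each smooth point. Call an irreducible multisection \emph{flat} if this restriction vanishes identically.

\emph{Step 1. Only finitely many rational multisections are flat.} The map $x\mapsto d\,x-H|_E$ to the Jacobian fibration is finite over the regular values. It sends a flat multisection onto the curve $\Gamma$ swept out by a finite monodromy orbit in $\R^2/\Z^2$. It suffices to show that only finitely many such $\Gamma$ are rational.

If $\pi$ is not isotrivial, its monodromy group has finite index in $SL_2(\Z)$. So a finite orbit consists of torsion points, say of order $m$. Then $\Gamma$ dominates the modular curve $X_1(m)$, which is rational for only finitely many $m$. If $\pi$ is isotrivial, its singular fibres are twelve cuspidal curves. The monodromy group is then cyclic of order six, and each local monodromy generates it. So $\Gamma\to\PP^1$ is totally ramified over twelve points. By the Riemann--Hurwitz formula, $\Gamma$ is rational only if it has degree one, and then it is the zero section.

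\emph{Step 2.} By (R3) and Step 1, there is a rational multisection $C_1$ which is not flat. By analyticity, $dy$ has rank two on a dense open subset of $C_1$. Shrink $\Delta$ so that a branch of $C_1$ is a graph $y=b(z)$, where $b:\bar\Delta\to\R^2$ is an embedding. Write $U$ as the graph $y=c(z)$ of a smooth map $c:\bar\Delta\to\R^2$.

For $n\equiv1\pmod d$, there is a rational map $\mu_n:X_s\dashrightarrow X_s$ over $\PP^1$, defined on the smooth fibres by
\begin{align*}
\mu_n(x)\sim nx-\tfrac{n-1}{d}H|_E .
\end{align*}
It multiplies $y$ by $n$. Thus $C_n=\mu_n(C_1)$ is a rational curve with the branch $y=nb(z)$. For large $n$, the map $b-c/n$ is $C^1$-close to $b$. So it is an embedding whose image contains a fixed ball, and hence a point of $\frac1n\Z^2$. This gives a transverse intersection of the branch with $U$.

The area of the branch tends to infinity with $n$, so $H\cdot C_n\to\infty$. On the other hand, $F\cdot C_n\leq F\cdot C_1$. Therefore $[C_n]\notin\Q H$ for large $n$.
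\end{proof}

\subsection{The Density Theorem}

\begin{thm}\label{dense}
Let $(X,H)$ be a real polarized K3 surface with $X(\R)\neq\emptyset$ and $\chi(X(\R))\neq-18$. There is a countable intersection of dense open subsets of $B$ on which the following holds. For every non-empty open set $U\subset X_s(\R)$, there is a non-constant morphism $f:\PP^1_{\R}\to X_s$ with $f(\PP^1(\R))\subset U$. In particular, $X_s$ contains infinitely many real rational curves, and their real points are dense in $X_s(\R)$.
\end{thm}
\begin{proof}
The real locus has a countable basis of connected open sets. So it suffices to show that the interior of $A_U$ is dense for each such $U$. Since $A_U$ is a countable union of compact sets, it is enough to show that $A_U\cap V$ is not meagre for any non-empty open set $V\subset B$.

By Lemma \ref{walls}, some $W_k$ meets $V$. Choose a product neighborhood $W\times[-\varepsilon,\varepsilon]\subset V$, where $W$ is open in $W_k$ and the second coordinate is $t=\omega_s\cdot k$. For $w$ in a residual subset of $W$, Proposition \ref{supply} gives a rational curve on $X_w$ with a branch transverse to $U$. Its class is $\beta=\lambda H+\lambda' k$ with $\lambda'\neq0$. Along the path $s(t)=(w,t)$ we have
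\begin{align*}
\eta_{s(t)}\cdot\beta=0,\qquad\omega_{s(t)}\cdot\beta=\lambda' t .
\end{align*}
By Proposition \ref{birth}, the slice $\{t\mid(w,t)\in A_U\}$ contains an interval. If $A_U\cap V$ were meagre, then by the Kuratowski--Ulam theorem this slice would be meagre for a residual set of $w$. This is a contradiction.
\end{proof}

\begin{rmk}\label{limits}
We have not proved that every real K3 surface with a real point contains a real rational curve. Theorem \ref{exist} leaves out the surfaces which violate (\ref{hyp}). For these, the boundary of the disc given by Theorem \ref{wall} could collapse. It also leaves out components of genus at least two, for which we have only Theorems \ref{ae} and \ref{dense}. When $\chi=-18$, the lattice $\Lambda_+$ has rank one and there is no wall to cross. Finally, we do not know whether the conclusion of Theorem \ref{dense} holds for every $s\in B$.
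\end{rmk}

\end{document}
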